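# Coulomb gauges for weak connections by averaging and projecting

Claude

*Autonomous unpublished manuscript*

**Abstract.** Caniato and Rivière proved that a weak connection on the 5-ball whose curvature has small Morrey norm admits a controlled Coulomb gauge. They deduced partial regularity for stationary weak Yang–Mills connections. We give a short proof that works in every dimension $n\ge4$ and needs no slicing hypothesis. We average a frame by parallel transport, project it to the group, halve the scale, and repeat. The limit is a gauge in which the connection is bounded pointwise by the Riesz potential of its curvature.

## 1. Introduction

Let $B\subset\mathbb R^n$ be the unit ball and let $G$ be a compact matrix Lie group with Lie algebra $\mathfrak g$. After conjugation, $G\subset U(N)$. We use the Frobenius norm on $\mathbb M=\mathbb C^{N\times N}$; another invariant inner product on $\mathfrak g$ changes only the constants. Unless stated otherwise, constants depend only on $n$ and $G$.

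A *connection* is a $\mathfrak g$-valued 1-form $A\in L^2(B)$. Its curvature is the distribution $F_A=dA+A\wedge A$, and $A^g=g^{-1}dg+g^{-1}Ag$. Extending functions by zero, put
$$
I_\alpha f(x)=\int\frac{f(y)\,dy}{|x-y|^{n-\alpha}},\qquad I=I_1,\qquad
\|f\|_{M^p}^p=\sup_{x,\,r>0}r^{4-n}\int_{B_r(x)}|f|^p .
$$
For a function on a ball, it suffices to take centres $x$ in that ball.

A 1-form $b\in L^2(B)$ is *Coulomb* if $\int_B\langle b,d\zeta\rangle=0$ for all $\zeta\in W^{1,2}(B,\mathfrak g)$. This means that $d^*b=0$ and the normal component of $b$ vanishes on $\partial B$.

**Theorem A (pointwise gauge).** *Let $n\ge2$. There are $\varepsilon_0,C>0$ with the following property. If $A$ is a connection with $F_A\in L^1(B)$ and*
$$
\int_{B\cap B_r(x)}|F_A|\le\varepsilon_0\,r^{n-2}\qquad\text{for all }x\in B,\ r>0,
$$
*then there is $g\in W^{1,1}(B,G)$ with $|A^g|\le C\,I|F_A|$ almost everywhere in $B$.*

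**Theorem B (Coulomb gauge).** *Let $n\ge4$. There are $\varepsilon_1,C>0$ such that, for every connection with $\|F_A\|_{M^2}\le\varepsilon_1$, there is $g\in W^{1,2}(B,G)$ for which $A^g$ is Coulomb and*
$$
\|A^g\|_{M^4}+\|\nabla A^g\|_{M^2}\le C\|F_A\|_{M^2}.
$$

A connection with $F_A\in L^2$ is *Yang–Mills* if $\int\langle F_A,d_A\varphi\rangle=0$ for all $\mathfrak g$-valued 1-forms $\varphi\in C_c^\infty(B)$. It is *stationary* if, in addition, $\frac{d}{dt}\big|_{t=0}\int|F_{\Phi_t^*A}|^2=0$ for every smooth compactly supported flow $\Phi_t$.

Call $x$ *regular* if $A^g$ is smooth near $x$ for some $G$-valued $W^{1,2}$ map $g$ defined near $x$. The remaining points form the relatively closed set $\operatorname{Sing}A$.

**Theorem C (regularity).** *Let $n\ge4$. There is $\varepsilon_2>0$ such that every stationary Yang–Mills connection $A$ on $B$ satisfies:*

1. *If $\int_B|F_A|^2\le\varepsilon_2$, then $A^g\in C^\infty(B_{1/2})$ for some $g\in W^{1,2}(B_{1/2},G)$.*
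2. *$\mathcal H^{n-4}(\operatorname{Sing}A)=0$.*

### Previous results

Uhlenbeck [U] constructed Coulomb gauges for Sobolev connections with curvature small in $L^{n/2}$. Meyer–Rivière [MR] and Tao–Tian [TT] proved the Morrey version for smooth connections, and hence for limits of smooth connections with small Morrey curvature.

Regularity was proved in [MR] under such an approximability hypothesis. In [TT], following Tian [T], it was proved for Yang–Mills fields that are smooth off a closed set of finite $\mathcal H^{n-4}$ measure. Smith and Uhlenbeck [SmU] simplified the proof for that class. Sil [S] treated connection forms that already lie in a vanishing Morrey–Sobolev space or have small Morrey–Sobolev norm.

Caniato and Rivière [CR, Theorems 1.2–1.4] established Theorems B and C for $n=5$ and for the *weak connections* of Petrache–Rivière [PR]. These are connections with $F_A\in L^2$ whose restrictions to generic 4-dimensional slices are locally gauge equivalent to $L^4$ forms. I know of no other proof for this class.

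### What is new

The main work in [CR] is to approximate a weak connection by smooth ones while keeping the Morrey norm of the curvature small. This occupies Sections 2–5 and two appendices there. It uses four-dimensional gauge fixing on slices, two decompositions into good and bad cubes, extension theorems for Sobolev maps into $G$, and the topology of compact Lie groups.

Here all of that is replaced by Section 3, which proves Theorem A from the parallel transport equation, Poincaré's inequality and a scalar recursion. In the resulting gauge, ordinary mollification gives the approximation.

The conclusions are also stronger:

- Theorems B and C hold in all dimensions $n\ge4$, with no condition on slices. They contain [CR, Theorems 1.2–1.4], with the Coulomb gauge on the whole ball.
- Theorem A gives the pointwise bound that Tao and Tian [TT, §4] formulated as a heuristic and said they did not know how to achieve for non-abelian groups.

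After Section 3, one could finish by quoting [MR], as [CR] does. For completeness, Sections 4 and 5 prove the remaining steps by the methods of [U, MR, TT, P]. No theorem of gauge theory is assumed.

Several ideas in Section 3 have precedents. Averaging radial gauges over successive scales comes from [TT]. Averaging and then projecting is the device of Schoen–Uhlenbeck [ScU]. The splitting of the sum in Step 3 below is Hedberg's [H]. The new point is a recursion in which the previous gradient bound enters with coefficient exactly $1$, up to a quadratic error.

## 2. Standard tools

Besides textbook analysis, we use three linear results. None is needed for Theorem A.

Call $\omega\in L^2(B)$ *tangential* if $d^*\omega\in L^2$ and $\int\langle\omega,d\zeta\rangle=\int\langle d^*\omega,\zeta\rangle$ for all $\zeta\in C^\infty(\bar B,\mathfrak g)$. Write $D\omega=(d\omega,d^*\omega)$.

- **(L1)** (Adams [A].) If $n\ge4$, $1<p<q<\infty$ and $\frac1q=\frac1p-\frac\alpha4$, then $\|I_\alpha f\|_{M^q}\le C_{p,q}\|f\|_{M^p}$.
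- **(L2)** (Gaffney–Friedrichs; see [M].) A tangential 1-form on $B$ with $d\omega\in L^2$ lies in $W^{1,2}(B)$, has zero normal trace, and satisfies $\|\omega\|_{W^{1,2}}\le C\|D\omega\|_{L^2}$.
- **(L3)** (Helmholtz decomposition [FM].) For $2\le q<\infty$ and a 1-form $\omega\in L^q(B)$, there is a unique mean-zero $\mathcal N\omega\in W^{1,q}(B)$ such that $\omega-d\mathcal N\omega$ is Coulomb. The operator $\mathcal N$ is linear and bounded.

For $n\ge4$ and functions on $B$, the definition and Hölder's inequality give
$$
\int_{B_r(x)}|f|\le Cr^{n-4/p}\|f\|_{M^p},\qquad
\|f\|_{L^p}\le\|f\|_{M^p},\qquad
\|f\|_{M^4}\le C\|f\|_{L^n}.\tag{1}
$$

**Mollification.** For $z\in B$ and $0\le s\le1$, let
$$
\psi_{s,z}(x)=(1-s)x+sz .
$$
This maps $B$ into $B$ and moves points by at most $2s$. Fix a probability density $\phi\in C_c^\infty(B)$. For $0<s\le\frac12$ set $J_s\omega=\int\phi(z)\,\psi_{s,z}^*\omega\,dz$.

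This is a convolution followed by a dilation. Thus $J_s\omega$ is smooth on $\bar B$, $dJ_s=J_sd$, and $\|J_s\omega\|_{M^p}\le C\|\omega\|_{M^p}$. If $\omega\in L^p$ with $p<\infty$, then $J_s\omega\to\omega$ in $L^p$ as $s\to0$.

**Gauge covariance.** Mollifications of a map in $W^{1,2}\cap L^\infty$ converge in $W^{1,2}$ and, along a subsequence, boundedly almost everywhere. This justifies the Leibniz rule in the usual computation of
$$
F_{A^g}=g^{-1}F_Ag\qquad\text{for }A\in L^2,\ F_A\in L^1,\ g\in W^{1,2}(B,G).
$$
It also shows that the Yang–Mills equation may be tested with any compactly supported form in $W^{1,2}\cap L^\infty$. Since $d_A(g\varphi g^{-1})=g(d_{A^g}\varphi)g^{-1}$, the equation is invariant under $W^{1,2}$ gauge changes.

## 3. Proof of Theorem A

For $u:B\to\mathbb M$, write $\nabla_Au=du+Au$. If $u$ takes values in $G$, then $|\nabla_Au|=|A^u|$. We construct matrix-valued maps with controlled covariant derivative. They take values in $G$ only in the limit, so no topological question arises.

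Until §3.4, the connection $A$ is smooth on $\bar B$ and $F=F_A$. We write $\operatorname{av}_Uf$ for the mean of $f$ over $U$.

### 3.1. Averaging

For $f\ge0$ on $B$ and $0<t\le1$, define
$$
E_tf(x)=\operatorname{av}_{z\in B}f(\psi_{t,z}(x)),\qquad R_tf=\int_0^tE_sf\,ds .
$$
Thus $E_tf(x)$ is the mean of $f$ over $B_t((1-t)x)$, a ball contained in $B\cap B_{2t}(x)$. By Fubini,
$$
R_tf(x)\le C\int_0^1s^{-n}\int_{B\cap B_{2s}(x)}f\,dy\,ds\le C\,If(x).\tag{2}
$$
Note also that $I$ is bounded on $L^1(B)$.

**Lemma 1.** *For each smooth $u:\bar B\to\mathbb M$ and $0<t\le1$, there is a smooth $S_tu:\bar B\to\mathbb M$ with*
$$
|\nabla_AS_tu|\le E_t|\nabla_Au|+C\|u\|_\infty R_t|F|,\tag{3}
$$
$$
|S_tu-u|\le2R_t|\nabla_Au|.\tag{4}
$$
*There is also a smooth $v_0:\bar B\to G$ with $\int_B|\nabla_Av_0|\le C\int_B|F|$.*

*Proof.* Fix $z\in B$. Write $\psi_s=\psi_{s,z}$ and $\alpha_s(x)=A_{\psi_s(x)}(z-x)$. Define the parallel transport $P_s:\bar B\to G$ by $\partial_sP_s=P_s\alpha_s$, $P_0=1$. Put
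$$
w_s=P_s\,(u\circ\psi_s),\qquad \Theta_s=P_s(\psi_s^*A)P_s^{-1}-dP_s\,P_s^{-1}.
$$
Then $w_0=u$ and $\Theta_0=A$. Direct differentiation gives
$$
\begin{aligned}
dw_s+\Theta_sw_s&=P_s\,\psi_s^*(\nabla_Au),\\
\partial_sw_s&=P_s\,(\nabla_Au)_{\psi_s(x)}(z-x),\\
P_s^{-1}(\partial_s\Theta_s)P_s&=\partial_s\psi_s^*A-d\alpha_s+[\alpha_s,\psi_s^*A]=(1-s)\,F_{\psi_s(x)}(z-x,\cdot).
\end{aligned}
$$
By the first identity, $\nabla_Aw_t=P_t\psi_t^*(\nabla_Au)+(\Theta_0-\Theta_t)w_t$. Integrating the other two in $s$, we obtain
$$
|\nabla_Aw_t|\le(1-t)\,|\nabla_Au|\circ\psi_t+C\|u\|_\infty\int_0^t|F|\circ\psi_s\,ds,
$$
$$
|w_t-u|\le2\int_0^t|\nabla_Au|\circ\psi_s\,ds .
$$
Therefore $S_tu=\operatorname{av}_{z\in B}w_t$ satisfies (3) and (4).

For $u\equiv1$ and $t=1$, the map $w_1=P_1$ takes values in $G$. By the first inequality and (2),
$$
\operatorname{av}_{z\in B}\int_B|\nabla_Aw_1|\le C\int_BI|F|\le C\int_B|F|.
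$$
Take $v_0=w_1$ for a suitable $z$. ∎

### 3.2. Projecting

Let $\rho(X)=\operatorname{dist}(X,G)$ on $\mathbb M$.

**Lemma 2.** *There are $\delta>0$ and a bounded smooth map $\Pi:\mathbb M\to\mathbb M$, depending only on $G$, such that $\Pi(X)\in G$ whenever $\rho(X)\le\delta$. Every smooth $v:\bar B\to\mathbb M$ satisfies*
$$
|\nabla_A\Pi(v)|\le\big(1+C\min\{1,\rho(v)\}\big)\,|\nabla_Av|,\tag{5}
$$
$$
|d(\rho\circ v)|\le|\nabla_Av|\quad\text{a.e.}\tag{6}
$$

*Proof.* Choose $\delta$ so that the nearest point projection $\pi$ onto $G$ is smooth on $\{\rho<3\delta\}$. Let $\Pi=\chi(\rho)\pi$, where the cutoff $\chi$ equals $1$ on $[0,\delta]$ and $0$ on $[2\delta,\infty)$.

At points of $G$, the differential $\Pi'$ is an orthogonal projection. Since $\Pi'$ is bounded and Lipschitz, its operator norm at $X$ is at most $1+C\min\{1,\rho(X)\}$.

Left multiplication by $\gamma\in G$ is an isometry preserving $G$, so $\Pi(\gamma X)=\gamma\Pi(X)$. Differentiating in $\gamma$ gives $\Pi'(X)(\xi X)=\xi\,\Pi(X)$ for $\xi\in\mathfrak g$. Hence $\nabla_A\Pi(v)=\Pi'(v)\nabla_Av$, which proves (5).

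The function $\rho$ is $1$-Lipschitz and $G$-invariant. So (6) follows from
$$
\exp(sA_x(e))\,v(x+se)=v(x)+s\,(\nabla_Av)_x(e)+o(s).\qquad∎
$$

### 3.3. The iteration

Let $t_k=2^{-k}$. Starting from the map $v_0$ of Lemma 1, define
$$
u_k=\Pi(v_k),\qquad v_{k+1}=S_{t_{k+1}}u_k .
$$
All these maps are smooth, and $|u_k|\le C$.

**Proposition 3.** *There are $\varepsilon,C>0$, depending only on $n$ and $G$, with the following property. Let $K\ge1$, and suppose that $\int_{B\cap B_r(x)}|F|\le\varepsilon r^{n-2}$ for all $x\in B$ and $r\ge t_K$. Then*
$$
|\nabla_Au_K|\le C\,I|F|\quad\text{in }B,\qquad\qquad \int_B\rho(u_K)\le Ct_K\int_B|F| .
$$

*Proof.* Fix $x\in B$ and let $U_k=B\cap B_{2t_k}(x)$, so that $U_{-1}=U_0=B$. These sets are convex and have volume comparable to $t_k^n$.

For $k\ge0$ and $s\le t_{k+1}$, each $\psi_{s,z}$ maps $U_{k+1}$ into $U_k$, with Jacobian at least $2^{-n}$. So on $U_{k+1}$ the functions $E_{t_{k+1}}f$ and $R_{t_{k+1}}f$ depend only on $f|_{U_k}$. For $f\ge0$ they satisfy
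$$
\sup_{U_{k+1}}E_{t_{k+1}}f\le C\operatorname{av}_{U_k}f,\qquad
\operatorname{av}_{U_{k+1}}R_{t_{k+1}}f\le Ct_k\operatorname{av}_{U_k}f.\tag{7}
$$

For $0\le k\le K$ define three numbers:
$$
m_k=\sup_{U_k}E_{t_k}|\nabla_Au_{k-1}|,\qquad
\rho_k=\operatorname{av}_{U_k}\rho(v_k),\qquad
f_k=t_k\operatorname{av}_{U_{k-1}}|F| .
$$
Here $m_0=0$ by convention, and $\rho_0=0$. The hypothesis and summation of a geometric series give, respectively,
$$
t_kf_k\le C\varepsilon,\qquad \sum_kf_k\le C\,I|F|(x).\tag{8}
$$

**Step 1: the recursion.** Put $e_0=|\nabla_Av_0|$ and $e_k=R_{t_k}|F|$ for $k\ge1$. By Lemma 1 and (7), we have $|\nabla_Av_k|\le m_k+Ce_k$ on $U_k$, and $\operatorname{av}_{U_k}e_k\le Cf_k$. Then (5) gives
$$
|\nabla_Au_k|\le m_k+Cm_k\min\{1,\rho(v_k)\}+Ce_k\qquad\text{on }U_k.\tag{9}
$$
Apply $E_{t_{k+1}}$. It preserves the constant $m_k$, and (7) bounds the other two terms. Thus
$$
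m_{k+1}\le m_k+C\rho_km_k+Cf_k.\tag{10}
$$

Next, (9) gives $\operatorname{av}_{U_k}|\nabla_Au_k|\le C(m_k+f_k)$. Suppose that $\rho_k\le\delta/2$. Then $\rho(v_k)\le\delta$ on at least half of $U_k$, and $\rho(u_k)=0$ there. Apply Poincaré's inequality for functions vanishing on half of a convex set [GT, Lemma 7.16]. With (6), it yields
$$
\operatorname{av}_{U_k}\rho(u_k)\le Ct_k\operatorname{av}_{U_k}|\nabla_Au_k|\le Ct_k(m_k+f_k).\tag{11}
$$
By (4), $\rho(v_{k+1})\le\rho(u_k)+2R_{t_{k+1}}|\nabla_Au_k|$. Averaging over $U_{k+1}$ and using (7), we get
$$
\rho_{k+1}\le Ct_k(m_k+f_k)\qquad\text{if }\rho_k\le\delta/2.\tag{12}
$$

**Step 2: smallness persists.** Let $L\ge1$ bound the constants in (8), (10) and (12). Take $\varepsilon$ so small that $3L^3\varepsilon\le\min\{\delta/2,\,1/(2L)\}$. We claim that
$$
t_km_k\le2L^2\varepsilon,\qquad\rho_k\le3L^3\varepsilon\qquad(0\le k\le K).\tag{13}
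$$
This holds for $k=0$. If it holds for some $k<K$, then (10) and (12) give
$$
t_{k+1}m_{k+1}\le\tfrac12\big(\tfrac32\,t_km_k+L^2\varepsilon\big)\le2L^2\varepsilon,\qquad
\rho_{k+1}\le L(2L^2+L)\varepsilon\le3L^3\varepsilon .
$$
This proves (13). In particular, (11) and (12) are available at every step.

**Step 3: summing the quadratic errors.** Let $\mu=\max_{k\le K}(m_k+f_k)$, which is finite. By (12), $\rho_k\le Ct_k\mu$. Together with (13), this gives
$$
\rho_km_k\le C\min\{\varepsilon^2/t_k,\ t_k\mu^2\}.
$$
Use the first bound when $t_k\mu\ge\varepsilon$ and the second otherwise. Both sums are geometric, so $\sum_k\rho_km_k\le C\varepsilon\mu$. Summing (10) and using (8),
$$
\mu\le C\varepsilon\mu+C\,I|F|(x).
$$
For small $\varepsilon$ we conclude that $\mu\le C\,I|F|(x)$.

Since $x\in U_K$, (9) and (2) now give $|\nabla_Au_K(x)|\le C\,I|F|(x)$. Also, (11) gives
$$
\operatorname{av}_{B\cap B_{2t_K}(x)}\rho(u_K)\le Ct_K\,I|F|(x).
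$$
Integrating over $x\in B$ and applying Fubini proves the second assertion. ∎

### 3.4. Rough connections

Let $A$ be as in Theorem A, with $\varepsilon_0=\varepsilon/2$. Then $A\in L^2$ and $dA=F_A-A\wedge A\in L^1$. Hence $J_sA\to A$ in $L^2$ and $F_{J_sA}\to F_A$ in $L^1$. Choose $s_K\to0$ so that $A_K=J_{s_K}A$ satisfies
$$
\|F_{A_K}-F_A\|_{L^1}\le\varepsilon_0\,t_K^{\,n-2}.
$$
Proposition 3 only involves radii $r\ge t_K$, so it applies to $A_K$. It gives uniformly bounded smooth maps $g_K:\bar B\to\mathbb M$ with
$$
|dg_K+A_Kg_K|\le C\,I|F_{A_K}|,\qquad\int_B\rho(g_K)\to0.\tag{14}
$$

Both $A_K$ and $I|F_{A_K}|$ converge in $L^1(B)$, so the forms $dg_K$ are equi-integrable. By the Rellich and Dunford–Pettis theorems, a subsequence of $g_K$ converges almost everywhere and weakly in $W^{1,1}$ to a map $g$. By (14), $g$ takes values in $G$.

Moreover $dg_K+A_Kg_K\rightharpoonup\nabla_Ag$ in $L^1$. Lower semicontinuity gives $\int_V|\nabla_Ag|\le C\int_VI|F_A|$ for every measurable $V\subset B$. Thus $|A^g|=|\nabla_Ag|\le C\,I|F_A|$ almost everywhere. This proves Theorem A. ∎

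## 4. Proof of Theorem B

From now on $n\ge4$. We need only the following special case of the gauge theorem for smooth connections in [MR]. It is proved in §4.2.

**Proposition 4.** *There are $\kappa_0,C>0$ with the following property. Let $a$ be a smooth connection on $\bar B$, let $0<\kappa\le\kappa_0$, and suppose that $\|F_{sa}\|_{M^2}\le\kappa$ for all $s\in[0,1]$. Then there is $h\in W^{1,2}(B,G)$ such that $a^h$ is Coulomb and $\|a^h\|_{M^4}+\|\nabla a^h\|_{M^2}\le C\kappa$.*

### 4.1. Reduction to the smooth case

Let $\eta=\|F_A\|_{M^2}\le\varepsilon_1$, with $\varepsilon_1\le1$ small. By (1), Theorem A applies. By (L1), the resulting form $a=A^g$ satisfies
$$
\|a\|_{M^4}\le C\eta .
$$
In particular $dg=ga-Ag\in L^2$, so $g\in W^{1,2}(B,G)$. If $\eta=0$, we are done. Otherwise,
$$
da=g^{-1}F_Ag-a\wedge a,\qquad\text{so}\qquad\|da\|_{M^2}\le C\eta .
$$

The smooth forms $a_j=J_{1/j}a$ converge to $a$ in $L^4$ and obey the same two bounds. Hence $F_{sa_j}=s\,da_j+s^2a_j\wedge a_j$ has $M^2$ norm at most $C\eta$ for $s\in[0,1]$. Proposition 4 gives Coulomb forms $b_j=a_j^{h_j}$ with
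$$
\|b_j\|_{M^4}+\|\nabla b_j\|_{M^2}\le C\eta .
$$

Since $dh_j=h_jb_j-a_jh_j$, both $h_j$ and $b_j$ are bounded in $W^{1,2}$. Along a subsequence they converge weakly and almost everywhere to $h\in W^{1,2}(B,G)$ and $b$, with $dh=hb-ah$. Thus $b=a^h=A^{gh}$. The Coulomb condition passes to the limit. So do the Morrey bounds, by lower semicontinuity on each ball. This proves Theorem B. ∎

### 4.2. The smooth case

We first record a linear estimate.

**Lemma 5.** *Let $\omega$ be a tangential 1-form with $D\omega\in M^2$. Then*
$$
|\omega|\le C\,I|D\omega|+C\|D\omega\|_{L^2}\quad\text{a.e. in }B,\tag{15}
$$
$$
\|\omega\|_{M^4}+\|\nabla\omega\|_{M^2}\le C\|D\omega\|_{M^2}.\tag{16}
$$

*Proof.* Let $\sigma(x)=x/|x|^2$, and extend $\omega$ to $B_2$ by $\sigma^*\omega$. By (L2) the normal trace vanishes, so the two traces on $\partial B$ agree and the extension lies in $W^{1,2}(B_2)$. Since $\sigma$ is conformal,
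$$
|D\sigma^*\omega|\le C(|D\omega|+|\omega|)\circ\sigma\qquad\text{on }B_2\setminus B .
$$

Multiply the extension by a cutoff in $C_c^\infty(B_2)$ equal to $1$ on $B$, and call the result $\tilde\omega$. The identity $-\Delta=dd^*+d^*d$ and the Newton kernel give $|\tilde\omega|\le C\,I|D\tilde\omega|$. Since $|x-\sigma(y)|\ge|x-y|$ for $x,y\in B$, it follows that
$$
|\omega|\le C\,I|D\omega|+C\,I|\omega|\qquad\text{in }B .
$$
Regard $I$ as an operator on functions on $B$. Then $I^2f\le C\,If$ for $f\ge0$, and $I^{n+1}$ has a bounded kernel. Iterating the last inequality gives $|\omega|\le C\,I|D\omega|+C\|\omega\|_{L^1}$. With (L2), this proves (15).

The $M^4$ bound in (16) follows from (15), (L1) and (1). Finally, apply (L2) to $\chi\omega$, where $\chi\in C_c^\infty(B_{2r}(x))$ is a standard cutoff equal to $1$ on $B_r(x)$:
$$
\int_{B\cap B_r(x)}|\nabla\omega|^2\le C\int_{B\cap B_{2r}(x)}\big(|D\omega|^2+r^{-2}|\omega|^2\big)\le Cr^{n-4}\big(\|D\omega\|_{M^2}^2+\|\omega\|_{M^4}^2\big).\qquad∎
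$$

*Proof of Proposition 4.* We use Uhlenbeck's continuity method. Fix $q=3n$. Let $T$ be the set of $s\in[0,1]$ for which there is $h\in W^{1,q}(B,G)$ such that $b=(sa)^h$ is Coulomb and $\|b\|_{M^4}^2\le\kappa$. Clearly $0\in T$.

For such $b$ we have $|Db|\le|F_{sa}|+C|b|^2$, so $\|Db\|_{M^2}\le C\kappa$. By (16),
$$
\|b\|_{M^4}+\|\nabla b\|_{M^2}\le C\kappa.\tag{17}
$$
For small $\kappa_0$, this improves the defining bound to $\|b\|_{M^4}^2\le\kappa/2$. It remains to show that $T$ is closed and open.

*Closedness.* Since $Db\in L^{q/2}$ and $q/2>n$, (15) shows that $b$ is bounded. Splitting the integral at distance $r$ and using (1),
$$
I|f|\le C\big(r\|f\|_\infty+r^{-1}\|f\|_{M^2}\big).
$$
Optimizing in $r$ gives $\|I|f|\|_\infty^2\le C\|f\|_{M^2}\|f\|_\infty$. Therefore, by (15),
$$
\|b\|_\infty^2\le C\kappa\big(\|F_{sa}\|_\infty+\|b\|_\infty^2\big)+C\kappa^2 .
$$
For small $\kappa_0$, this bounds $\|b\|_\infty$ in terms of $a$, uniformly for $s\in T$. Since $dh=hb-sah$, the maps $h$ are uniformly Lipschitz. Arzelà–Ascoli and weak lower semicontinuity show that $T$ is closed.

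*Openness.* Let $s\in T$, with $h$ and $b$ as above. Let $X$ be the space of mean-zero maps in $W^{1,q}(B,\mathfrak g)$. Since $W^{1,q}$ is a Banach algebra, (L3) defines a smooth map
$$
\Psi:\mathbb R\times X\to X,\qquad\Psi(s',\xi)=\mathcal N\big((s'a)^{h\exp\xi}\big).
$$
Its zeros correspond to Coulomb forms, and $\Psi(s,0)=0$. Its derivative in $\xi$ at that point is $\xi\mapsto\xi+\mathcal N[b,\xi]$. This is the identity plus a compact operator, so it is invertible if it is injective.

Let $\xi$ be in the kernel, so that $d\xi+[b,\xi]$ is Coulomb. For $\zeta\in C^\infty(\bar B,\mathfrak g)$, testing the Coulomb condition for $b$ with $[\xi,\zeta]$ gives
$$
\int\langle[b,\xi],d\zeta\rangle=-\sum_i\int\langle[b_i,\partial_i\xi],\zeta\rangle .
$$
Hence $d\xi$ is tangential and $|D\,d\xi|\le C|b||d\xi|$. By (16) and (17),
$$
\|d\xi\|_{M^4}\le C\|b\|_{M^4}\|d\xi\|_{M^4}\le C\kappa\|d\xi\|_{M^4}.
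$$
The norm is finite by (1), so $\xi=0$ when $\kappa_0$ is small.

For $s'$ near $s$, the implicit function theorem now gives a Coulomb form $(s'a)^{h\exp\xi}$ close to $b$ in $L^q$, hence in $M^4$. Since $\|b\|_{M^4}^2\le\kappa/2$, all $s'\in[0,1]$ near $s$ lie in $T$.

Thus $1\in T$, and (17) is the required estimate. ∎

## 5. Proof of Theorem C

For a 1-form $b$, write $H_b=|\nabla b|+|b|^2$.

**Lemma 6.** *There is $\kappa_1\in(0,1)$ such that every Yang–Mills connection $b\in W^{1,2}(B)$ with $d^*b=0$ and $\|H_b\|_{M^2}\le\kappa_1$ is smooth in $B$.*

*Proof.* Since $d^*b=0$, the Yang–Mills equation reads
$$
\Delta b_j=-\sum_i\big[b_i,\ \partial_ib_j+(F_b)_{ij}\big].\tag{18}
$$
In particular $|\Delta b|\le CH_b^{3/2}$.

For $B_r(x)\subset B$, put $\nu(r)=\|H_b\mathbf 1_{B_r(x)}\|_{M^2}$. Then $\|\mathbf 1_{B_r(x)}\Delta b\|_{M^{4/3}}\le C\nu(r)^{3/2}$. Let $w$ be the Newton potential of $\mathbf 1_{B_r(x)}\Delta b$. By (L1) with $\alpha=1$ and $\alpha=2$,
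$$
\|\nabla w\|_{M^2}+\|w\|_{M^4}\le C\nu(r)^{3/2},\qquad\text{so}\qquad\|H_w\|_{M^2}\le C\nu(r)^{3/2}.
$$

The form $b-w$ is harmonic in $B_r(x)$, so $H_{b-w}$ is subharmonic there. By the mean value inequality and (1), $H_{b-w}\le Cr^{-2}\nu(r)$ on $B_{r/2}(x)$. Hence, for $0<\theta\le\frac12$,
$$
\nu(\theta r)\le C\big(\theta^2+\kappa_1^{1/2}\big)\,\nu(r).
$$
Choose $\theta$ and then $\kappa_1$ so that the factor is at most $\theta^{3/2}$. Iteration gives $\nu(r)=O(r^{3/2})$, locally uniformly in $x$. By (1),
$$
\int_{B_r(x)}|\Delta b|\le Cr^{n-3}\nu(r)^{3/2}=O(r^{n-3/4}).
$$

Since $n-\frac34>n-1$, summation over dyadic annuli shows that $I(\mathbf 1_{B'}|\Delta b|)$ is bounded on each ball $B'\Subset B$. So $\nabla b$ is locally bounded. Then (18) gives $b\in C^{1,\alpha}_{\rm loc}$ for $\alpha<1$, and Schauder estimates give $b\in C^\infty$. ∎

*Proof of Theorem C.* We first recall Price's monotonicity argument [P], which needs only $F=F_A\in L^2$. Write $|F|^2=\sum_{i<j}|F_{ij}|^2$. Since $F_{\Phi_t^*A}=\Phi_t^*F$, a change of variables turns stationarity into
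$$
\int|F|^2\operatorname{div}Y=2\sum_{i,j,k}\int\langle F_{ik},F_{jk}\rangle\,\partial_iY_j\qquad\text{for all }Y\in C_c^\infty(B,\mathbb R^n).
$$
For $B_r(x)\subset B$, take $Y(y)=\chi(\tau)(y-x)$ with $\tau=|y-x|/r$. Here $\chi$ is a nonincreasing cutoff, equal to $1$ near $0$ and supported in $[0,1)$. Then
$$
\int\big((n-4)\chi(\tau)+\tau\chi'(\tau)\big)|F|^2=2\int\tau\chi'(\tau)\,\Big|F\Big(\frac{y-x}{|y-x|},\cdot\Big)\Big|^2\le0 .
$$
This says that $r^{4-n}\int\chi(\tau)|F|^2$ is nondecreasing in $r$. Letting $\chi\uparrow\mathbf 1_{[0,1)}$, the same holds for $r^{4-n}\int_{B_r(x)}|F|^2$.

If $\int_B|F|^2\le\varepsilon_2$, monotonicity gives $\|F\mathbf 1_{B_{3/4}}\|_{M^2}^2\le4^{n-4}\varepsilon_2$. The Morrey norms in Theorem B and Lemma 6 are invariant under rescaling of connections. So for small $\varepsilon_2$, Theorem B gives $g\in W^{1,2}(B_{3/4},G)$ with $d^*A^g=0$ and $\|H_{A^g}\|_{M^2}\le\kappa_1$. By Section 2, $A^g$ is Yang–Mills. By Lemma 6, it is smooth in $B_{3/4}$. This proves part 1.

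By part 1 and scaling,
$$
\operatorname{Sing}A\subset\Big\{x\in B:\ \limsup_{r\to0}\,r^{4-n}\int_{B_r(x)}|F|^2>0\Big\}.
$$
Because $|F|^2\in L^1$, the set on the right is $\mathcal H^{n-4}$-null by the standard covering argument [EG, §2.4.3]. This proves part 2. ∎
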